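\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\mA}{\mathsf A}
\newcommand{\mB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

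\begin{document}

\title[Energy-critical NLS in 3D under random perturbations]{Global existence for the energy-critical NLS in three dimensions under random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing quintic Schr\"odinger equation on $\R^3$ with large data below the energy space. We show that there is $s_0<1$ such that the unit-scale Wiener randomization of any $f\in H^s(\R^3)$, $s>s_0$, almost surely gives rise to a unique global solution. Its nonlinear part stays in $H^1$ and grows at most polynomially. No symmetry, smallness or decay is assumed. The obstruction is a concentrated piece of the solution that travels with a wave packet of the random linear evolution and absorbs its energy. We exclude it by combining critical Strichartz estimates with a nonlinear local energy decay estimate whose weight moves with the wave packets. The latter comes from a localized Morawetz inequality whose multiplier solves a Monge--Amp\`ere equation.
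\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the defocusing quintic Schr\"odinger equation in three space dimensions,
\begin{equation}\label{nls}\tag{NLS}
i\partial_tu+\Delta u=\N(u):=|u|^4u,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
Its smooth solutions conserve the mass and the energy
\[
\int_{\R^3}|u|^2\,dx,\qquad \int_{\R^3}\frac12|\nabla u|^2+\frac16|u|^6\,dx .
\]
The energy is invariant under the scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$, so the critical regularity is $s_c=1$. Solutions in $H^1$ are global \cite{CKSTT}, while the Cauchy problem is ill-posed in $H^s$ for $s<1$ \cite{CCT}. Randomizing the data restores a local flow below $H^1$ \cite{Brereton}. These local solutions have infinite energy, and it has remained open whether they are global when the data are large. We prove that they are, for $s$ close to $1$.

\subsection{Main result}
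Fix $\psi\in C_c^\infty([-1,1]^3)$ with $\sum_{k\in\Z^3}\psi(\cdot-k)=1$. Let $(g_k)_{k\in\Z^3}$ be complex random variables whose real and imaginary parts $X$ are independent, centered, and satisfy $\mathbf E e^{\gamma X}\le e^{c\gamma^2}$ for all $\gamma\in\R$ and a fixed $c$. The \emph{Wiener randomization} of $f\in L^2(\R^3)$ is
\begin{equation}\label{rand}
f^\omega=\sum_{k\in\Z^3}g_k(\omega)f_k,\qquad f_k=\psi(D-k)f .
\end{equation}

\begin{theorem}[Probabilistic global well-posedness]\label{main}
There are absolute constants $s_0<1$ and $C>0$ with the following property. Let $s\in(s_0,1)$ and $f\in H^s(\R^3)$. For almost every $\omega$ and for all $v_0\in H^1(\R^3)$, equation \eqref{nls} with data $u(0)=f^\omega+v_0$ has a unique solution
\[
u\in e^{it\Delta}f^\omega+C(\R;H^1(\R^3)).
\]
Moreover $u\in L^{10}([-T,T]\times\R^3)$ for every $T>0$, and
\begin{equation}\label{growth}
\|u(t)-e^{it\Delta}f^\omega\|_{H^1}\le C(\omega,s,f,v_0)\,\jb t^{C(1-s)},\qquad t\in\R .
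\end{equation}
\end{theorem}

\begin{remark}
The randomization \eqref{rand} gains no derivative in general. For instance, $f$ may be a lacunary sum of bumps of unit size with frequency $K$ and amplitude about $K^{-s}$. For Gaussian $g_k$, the gradient of $e^{it\Delta}f^\omega$ then lies in no Lebesgue space.
\end{remark}

\begin{remark}
The threshold $s_0$ is effective, but it is very close to $1$ and we have not tried to lower it. We do not prove scattering, which would require a bound in \eqref{growth} that is uniform in time.
\end{remark}

The proof also gives large supercritical solutions without randomization, for data in a modulation space.

\begin{corollary}[Deterministic global well-posedness]\label{cor}
Let $s\in(s_0,1)$ and $\sum_k\jb k^s\|f_k\|_{L^2}<\infty$. Then the conclusions of Theorem~\ref{main} hold with $f$ in place of $f^\omega$.
\end{corollary}

\subsection{Background}

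\subsubsection{Probabilistic global theory at the energy-critical exponent}
The probabilistic Cauchy theory goes back to Bourgain \cite{B96} and to Burq and Tzvetkov \cite{BT}. For the randomization \eqref{rand}, B\'enyi, Oh and Pocovnicu \cite{BOP} reduced global existence for the cubic equation on $\R^4$ to an a priori bound on the energy of $u-e^{it\Delta}f^\omega$, which they left as a hypothesis. Brereton \cite{Brereton} constructed local solutions to \eqref{nls} and obtained a conditional global result of the same kind. The energy bound was then proved by Oh, Okamoto and Pocovnicu \cite{OOP} in dimensions $5$ and $6$, where the nonlinearity has lower degree. In dimension $4$, Killip, Murphy and Visan \cite{KMV} and Dodson, L\"uhrmann and Mendelson \cite{DLM} proved it, together with scattering, for radial $f$.

Another line of work changes the randomization so that the linear evolution gains derivatives. Spitz \cite{Spitz} treated non-radial data on $\R^4$ by also randomizing in physical space and in the angular variable. The result closest to ours is due to Shen, Soffer and Wu \cite{SSW}. They replace the unit cubes at frequency $K$ by cubes of side $K^{-a}$ with $a>10$, and prove almost sure scattering for \eqref{nls} at every regularity. Their argument rests on the bound $\Delta e^{it\Delta}f^\omega\in L^2_tL^\infty_x$, which fails for \eqref{rand} by more than one derivative. For \eqref{nls} with the randomization \eqref{rand}, we know of no published global result for large data that covers every $f\in H^s$, or even every radial $f\in H^s$, for some $s<1$.

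\subsubsection{The critical-weighted strategy}
To study ground states under random perturbations, Camps \cite{Camps} splits the forcing term into a part measured in critical norms and a localized part measured by local energy decay (see also Koch and Marzuola \cite{KM}). Our proof contains a similar splitting. In \cite{Camps} the localization is provided by a ground state at rest, and the decay estimate is linear. Here it is provided by the wave packets of the random data, which move at high speed, and the decay estimate must hold for a large nonlinear solution. The idea of estimating the potential energy along random wave packets is due to Bringmann \cite{Bringmann}, who used the flux through light cones for the wave equation. That tool has no counterpart for \eqref{nls}.

\subsubsection{Monge--Amp\`ere multipliers}
The use of a Monge--Amp\`ere equation to build a multiplier is not ours. Serre \cite{Serre} used optimal transport maps to bound $\iint\rho^{1/d}p$ for a gas of density $\rho$ and pressure $p$. For \eqref{nls} this quantity is $\iint|u|^{20/3}$. His theorem needs a positive stress tensor, which the quantum pressure destroys, and it involves the total mass, whereas we need the local mass. We therefore use an equation of Aubin--Yau type \cite{Aubin,Yau}, whose zeroth order term localizes the estimate. The sign of the quantum term comes from a third derivative computation in the spirit of Calabi \cite{Calabi} and Kolesnikov \cite{Kol}.

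\subsection{Organization of the paper}

\subsubsection{Morawetz and probabilistic estimates}
In Section~\ref{s:mor} we prove two bounds on $\iint|u|^{20/3}$, both polynomial in the energy. The first improves on short time intervals, and the second improves where the local mass is small. In Section~\ref{s:prob} we dominate each dyadic block of the random linear evolution by a superposition of moving tubes.

\subsubsection{Local energy decay along the wave packets}
Section~\ref{s:tube} contains the main deterministic estimate, Proposition~\ref{p:tube}. Its exponents can be understood from the following heuristic, which is not used in the proofs. A bubble of unit energy and size $K^{-1}$ that spends a total time $t$ in a wave packet of frequency $K$ exchanges an energy $K^{3/2-s}t$ with it. For $s$ near $1$ we thus need $t\ll K^{-1/2}$. A bound on $\iint|u|^{20/3}$ only gives $t\lesssim K^{-1/3}$. However, the packet moves at speed $K$ and meets each portion of the mass only once. The local mass is therefore small along the packet, except during a few short intervals. Applying one Morawetz bound in each regime gives $t\lesssim K^{-1/3-3/16}=K^{-1/2-1/48}$.

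\subsubsection{Outline of the proof of Theorem~\ref{main}}
In Section~\ref{s:proof} we use the high-low decomposition of \cite{B98,CO,SSW} and the modified energy of \cite{OOP}. The random frequencies below $N$ go into the nonlinear part, whose energy is then at most $N^{C(1-s)}$. Proposition~\ref{p:tube} shows that the higher frequencies change this energy by a negative power of $N$ per unit time. Once the energy is bounded, we compare with the solutions of \cite{CKSTT}, as in \cite{BOP,KMV}.

\medskip
\noindent\textbf{Notations.}
The letters $K,M,N,n$ denote dyadic integers. The multiplier $P_{\le M}$ has a smooth symbol equal to $1$ for $|\xi|\le M$ and supported in $|\xi|\le 2M$. We set $P_M=P_{\le M}-P_{\le M/2}$ and $P_{>M}=1-P_{\le M}$. A constant $C$ appearing in an exponent is always absolute. Implicit constants are absolute in Sections~\ref{s:mor} and~\ref{s:tube}. Elsewhere they may depend on $s$, $f$, $\psi$ and the laws of the $g_k$. A \emph{smooth solution} is continuous in time with values in every $H^m(\R^3)$.

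We use the Strichartz estimates, including the endpoint \cite{KT}, and the local smoothing estimate \cite{CS}
\begin{equation}\label{ls}
\sup_{x_0}\int_{-1}^{1}\int_{|x-x_0|\le2}|\nabla e^{it\Delta}\phi|^2\,dx\,dt\lesssim\|\phi\|_{H^{1/2}}^2 .
\end{equation}
We also set
\[
\|v\|_{S(I)}=\|\nabla v\|_{L^{10/3}_{t,x}(I\times\R^3)}+\|\nabla v\|_{L^{10}_tL^{30/13}_x(I\times\R^3)}\gtrsim\|v\|_{L^{10}_{t,x}(I\times\R^3)} .
\]

\begin{theorem}[\cite{CKSTT}]\label{t:ckstt}
If $\|\phi\|_{H^1}\le A$, then \eqref{nls} has a global solution $U$ with data $\phi$, and $\|U\|_{S(\R)}\le C(A)$. If $\phi\in H^m$ for every $m$, then $U$ is smooth.
\end{theorem}

\section{Morawetz estimates with a Monge--Amp\`ere weight}\label{s:mor}

\subsection{The weight}
Let $\T=\R^3/L\Z^3$ with $L\ge1$. We identify functions on $\T$ with periodic functions on $\R^3$. No constant below depends on $L$. The next lemma is proved in Appendix~\ref{s:app}.

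\begin{lemma}\label{l:weight}
Let $\rho\ge0$ be smooth on $I\times\T$. There is a unique smooth real function $\ph$ on $I\times\T$ such that $\mA:=\mathrm{Id}+D^2\ph$ is positive definite and
\begin{equation}\label{ma}
\det\mA=e^{\ph}(1+\rho).
\end{equation}
At each time, the weight $w=e^\ph$ has the following properties.
\begin{enumerate}
\item[(i)] $\ph\le0$ and $|\nabla\ph|^2\le2|\ph|$. In particular $w(|\nabla\ph|^2+|\nabla\ph|^4)\lesssim1-w\le1$.
\item[(ii)] $\int_\T(1-w)=\int_\T w\rho$.
\item[(iii)] For $\kappa\in(0,1)$ there is $c(\kappa)>0$ such that $\ph(x_0)\ge-\kappa$ whenever $\int_{\R^3}\jb{x-x_0}^{-4}\rho\,dx\le c(\kappa)$.
\end{enumerate}
\end{lemma}

\subsection{The monotonicity formula}
Let $z$ be a smooth function on $I\times\T$ such that
\begin{equation}\label{zeq}
i\partial_tz+\Delta z=Vz+H,
\end{equation}
with $V$ real. Put $\rho=|z|^2$, $j=2\Im(\bar z\nabla z)$ and $\mathsf S=4\Re(\nabla\bar z\otimes\nabla z)$. The local conservation laws are
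\begin{align}
\partial_t\rho+\dv j&=2\Im(\bar zH),\label{mass}\\
\partial_tj+\dv\mathsf S-\nabla\Delta\rho&=-2\rho\nabla V+4\Re(\bar H\nabla z)-2\nabla\Re(\bar zH).\label{mom}
\end{align}

\begin{proposition}\label{p:mono}
There are absolute constants $\kappa_0\in(0,1/2)$ and $C$ such that the weight associated with $\rho=|z|^2$ satisfies
\[
\frac d{dt}\int_\T j\cdot\nabla w\ \ge\ -2\int_\T\rho\,\nabla V\cdot\nabla w-C\int_\T\big(|\nabla z|^2+|H|^2+\iota(t)|z|^2\big).
\]
Here $\iota(t)=0$ if $\ph(t,\cdot)\ge-\kappa_0$ on $\T$, and $\iota(t)=1$ otherwise.
\end{proposition}

\begin{proof}
All integrals are over $\T$. We write
\[
\sigma=1+\rho,\quad\mu=w\sigma=\det\mA,\quad\mB=D^2\ph,\quad q=j/\sigma,\quad\gamma=\log\sigma,\quad\ell=\log\mu=\gamma+\ph,
\]
and $\mathcal D=\int\mu(|\nabla\ph|^2+|\nabla\ph|^4)$. Since $\rho\mathsf S=j\otimes j+\nabla\rho\otimes\nabla\rho$, we have
\begin{equation}\label{kin}
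\mathsf S=\frac{j\otimes j+\nabla\rho\otimes\nabla\rho+\mathsf S}{\sigma},\qquad\mu\big(|q|^2+|\nabla\gamma|^2\big)\le4w|\nabla z|^2 .
\end{equation}
Moreover $D^2w=w(\mB+\nabla\ph\otimes\nabla\ph)\ge-\mathrm{Id}$. By \eqref{mom} and \eqref{kin},
\[
\frac d{dt}\int j\cdot\nabla w+2\int\rho\,\nabla V\cdot\nabla w=\mathcal K+\mathcal Q+\mathcal R,
\]
where
\begin{align*}
\mathcal K&=\int j\cdot\nabla\partial_tw+\int\mu\big(\mB q\cdot q+(q\cdot\nabla\ph)^2\big),\\
\mathcal Q&=-\int\mu\,(\mB+\nabla\ph\otimes\nabla\ph):D^2\gamma,\\
\mathcal R&=\int\sigma^{-1}D^2w:\mathsf S+4\int\nabla w\cdot\Re(\bar H\nabla z)+2\int\Delta w\,\Re(\bar zH).
\end{align*}
We shall use twice that the cofactor matrix $\mu\mA^{-1}$ is divergence free.

\smallskip
\noindent\textbf{Step 1: the kinetic term.}
Let $\dot\ph=\partial_t\ph$ and $\mathcal T=\int j\cdot\nabla(w\dot\ph)=\int\mu\,q\cdot(\nabla\dot\ph+\dot\ph\nabla\ph)$. Differentiating \eqref{ma} in time and using \eqref{mass} gives
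\[
\dv(\mu\mA^{-1}\nabla\dot\ph)=\mu\dot\ph-w\dv j+2w\Im(\bar zH).
\]
We multiply by $\dot\ph$ and integrate:
\[
0=\int\mu\big(\mA^{-1}\nabla\dot\ph\cdot\nabla\dot\ph+\dot\ph^2\big)+\mathcal T+2\int w\dot\ph\Im(\bar zH).
\]
The first term of $\mathcal K$ is $\mathcal T$. Adding the last identity to $\mathcal K$ and writing $\mB=\mA-\mathrm{Id}$ completes two squares:
\[
\mathcal K=\int\mu\Big(|\mA^{1/2}q+\mA^{-1/2}\nabla\dot\ph|^2+(q\cdot\nabla\ph+\dot\ph)^2-|q|^2\Big)+2\int w\dot\ph\Im(\bar zH).
\]
Since $w|z|\le\mu^{1/2}$,
\[
2w|\dot\ph||z||H|\le\mu(q\cdot\nabla\ph+\dot\ph)^2+\mu|q|^2|\nabla\ph|^2+2|H|^2 .
\]
By \eqref{kin} and Lemma~\ref{l:weight}(i), we conclude that $\mathcal K\ge-C\int(|\nabla z|^2+|H|^2)$.

\smallskip
\noindent\textbf{Step 2: the quantum pressure.}
Using $\mB=\mA-\mathrm{Id}$, $\gamma=\ell-\ph$ and $\nabla\mu=\mu\nabla\ell$, we find
\begin{equation}\label{q1}
-\int\mu\,\mB:D^2\gamma=-\int\mu\,\mA:D^2\ell+\int\mu|\mB|^2-\int\mu|\nabla\ell|^2 .
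\end{equation}
The first term on the right is nonnegative. Indeed, let $\mA^{kl}$ be the entries of $\mA^{-1}$. Since $\ell=\log\det\mA$,
\[
\partial_{ij}\ell=\mA^{kl}\ph_{ijkl}-\tr(\mA^{-1}\partial_i\mA\,\mA^{-1}\partial_j\mA).
\]
As $\partial_k(\mu\mA^{kl})=0$, an integration by parts yields
\[
-\int\mu\,\mA:D^2\ell=\int\mu\,\mA^{kl}\ph_{ijk}\ph_{ijl}+\int\mu\,\mA_{ij}\tr(\mA^{-1}\partial_i\mA\,\mA^{-1}\partial_j\mA)\ge0 .
\]
The last term of \eqref{q1} is $O(\int|\nabla z|^2+\mathcal D)$ by \eqref{kin}. The remaining part of $\mathcal Q$ equals
\[
\int\mu\Big((\nabla\ell\cdot\nabla\ph)(\nabla\ph\cdot\nabla\gamma)+\mB\nabla\ph\cdot\nabla\gamma+\Delta\ph\,\nabla\ph\cdot\nabla\gamma\Big).
\]
Its integrand is at most $\frac14\mu|\mB|^2+C\mu|\nabla\ph|^2|\nabla\gamma|^2+C\mu|\nabla\ph|^4$ in modulus, and $\mu|\nabla\ph|^2|\nabla\gamma|^2\lesssim|\nabla z|^2$. Hence
\[
\mathcal Q\ge\frac34\int\mu|\mB|^2-C\int|\nabla z|^2-C\mathcal D .
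\]

\smallskip
\noindent\textbf{Step 3: the remainders.}
We have $\mathsf S\ge0$, $D^2w\ge-\mathrm{Id}$, $|\nabla w|\lesssim1$ and $|\Delta w||z|\lesssim\mu^{1/2}(|\mB|+|\nabla\ph|^2)$. Therefore
\[
\mathcal R\ge-\frac14\int\mu|\mB|^2-C\int(|\nabla z|^2+|H|^2)-C\mathcal D .
\]
Altogether,
\begin{equation}\label{sum}
\mathcal K+\mathcal Q+\mathcal R\ge\frac12\int\mu|\mB|^2-C\int(|\nabla z|^2+|H|^2)-C\mathcal D .
\end{equation}
By Lemma~\ref{l:weight}(i) and (ii), $\mathcal D\lesssim\int(1-w)(1+\rho)\le2\int\rho$. This settles the case $\iota=1$.

Assume now that $\ph\ge-\kappa_0$ on $\T$, so that $\mu\ge w\ge1/2$ and $|\nabla\ph|\le1$. We claim that
\begin{equation}\label{pt}
(\mu-1)\Delta\ph\ge-8\kappa_0\,\mu|\mB|^2 .
\end{equation}
Where $\mu\ge1$, we have $\Delta\ph=\tr\mA-3\ge3\mu^{1/3}-3\ge0$. Where $\mu<1$, we have $1-\mu\le\kappa_0$, and it is enough to check that $\Delta\ph\le4|\mB|^2$. This is clear if $|\mB|\ge1/2$. If $|\mB|<1/2$, it follows from $0>\log\det\mA\ge\tr\mB-|\mB|^2$. This proves \eqref{pt}.

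Since $\int\Delta\ph=0$, we deduce that
\[
\int\mu|\nabla\ph|^2+\int\mu\nabla\gamma\cdot\nabla\ph=-\int\mu\Delta\ph\le8\kappa_0\int\mu|\mB|^2 .
\]
Hence $\mathcal D\le2\int\mu|\nabla\ph|^2\le32\kappa_0\int\mu|\mB|^2+8\int|\nabla z|^2$. For $\kappa_0$ small, the first term is absorbed in \eqref{sum}.
\end{proof}

\subsection{Application to the quintic equation}

\begin{proposition}[Localized Morawetz estimates]\label{p:mor}
Let $u$ be a smooth solution to \eqref{nls} on $I=[t_1,t_2]$, with $0<|I|\le1$. Let $\chi\in C_c^\infty(\R^3;[0,1])$ satisfy $|\nabla\chi|+|\Delta\chi|\lesssim1$, and set $h(t)=\|\nabla u(t)\|_{L^2(\supp\chi)}$. Assume that, for some $A\ge1$,
\[
\|u\|_{L^\infty(I;L^2\cap L^6)}\le A,\qquad h(t_1)+h(t_2)\le A,\qquad\int_Ih^2\le A^2|I| .
\]
Let $m(t,x)=\int\jb{x-x'}^{-4}|u(t,x')|^2dx'$. Then, for every $\beta>0$,
\begin{align}
\int_I\int\chi^{8/3}|u|^{20/3}\,dx\,dt&\lesssim A^7|I|^{3/4},\label{mor1}\\
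\int_I\int_{\{m(t,\cdot)\le\beta\}}\chi^{8/3}|u|^{20/3}\,dx\,dt&\lesssim A^6\beta^{1/3}.\label{mor2}
\end{align}
\end{proposition}

\begin{proof}
We regard $z=\chi u$ as a function on a torus whose side $L$ is much larger than the diameter of $\supp\chi$. It solves \eqref{zeq} with $V=|u|^4$ near $\supp\chi$ and $H=2\nabla\chi\cdot\nabla u+u\Delta\chi$. Thus $\|\nabla z\|_{L^2}+\|H\|_{L^2}\lesssim h+A$.

Given $\lambda>0$ and $0<R\le1$, we apply Lemma~\ref{l:weight} and Proposition~\ref{p:mono} to $\lambda^{-1/2}z(R^2t,Rx)$, and we express the weight in the original variables. By Lemma~\ref{l:weight} and the inequality $\tr\mA\ge3(\det\mA)^{1/3}$,
\begin{equation}\label{wR}
R^2|\nabla w|^2\lesssim1-w,\qquad\int(1-w)\le\frac{A^2}\lambda,\qquad R^2\Delta w\ge3\lambda^{-1/3}w^{4/3}|z|^{2/3}-3 .
\end{equation}
For $\mathcal M=R^2\int j\cdot\nabla w$, Proposition~\ref{p:mono} becomes
\[
\mathcal M'\ge-2R^2\int|z|^2\nabla V\cdot\nabla w-C(h^2+A^2)-C\iota R^{-2}A^2 .
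\]
Now $2|z|^2\nabla V=\frac43\chi^2\nabla|u|^6$. We integrate by parts in $x$, use \eqref{wR}, and integrate in time:
\begin{equation}\label{morR}
\lambda^{-1/3}\int_I\int w^{4/3}\chi^{8/3}|u|^{20/3}\lesssim|\mathcal M(t_1)|+|\mathcal M(t_2)|+A^6|I|+R^{-2}A^2\int_I\iota .
\end{equation}
By \eqref{wR} and H\"older's inequality,
\[
|\mathcal M(t_i)|\lesssim RA\Big(\int|z|^2(1-w)\Big)^{1/2}\lesssim RA^2\min\big(1,(A^2/\lambda)^{1/3}\big).
\]

To prove \eqref{mor1}, note that the rescaled density has $L^3$ norm at most $A^2/(\lambda R)$ on its torus. We take $\lambda=C_0A^2/R$ with $C_0$ large. Lemma~\ref{l:weight}(iii) then gives $w\ge e^{-\kappa_0}$ everywhere, and $\iota\equiv0$. By \eqref{morR}, the left-hand side of \eqref{mor1} is $\lesssim A^7R^{-1/3}(R^{4/3}+|I|)$. We choose $R=|I|^{3/4}$.

To prove \eqref{mor2}, we take $R=1$ and $\lambda=C_0\beta$. For $x\in\supp\chi$, the periodic copies of $z$ contribute $O(L^{-4}A^2)$ to the integral in Lemma~\ref{l:weight}(iii). If $L$ is large enough, we thus have $w(t,x)\ge e^{-\kappa_0}$ whenever $x\in\supp\chi$ and $m(t,x)\le\beta$. We conclude by \eqref{morR}.
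\end{proof}

\section{Probabilistic estimates for the linear evolution}\label{s:prob}

\subsection{Tube weights}

\begin{definition}
A \emph{tube weight of frequency $K$} is a function
\[
\W(t,x)=\int\jb{x-y-2t\xi}^{-4}\,d\nu(y,\xi),
\]
where $\nu$ is a probability measure on $\R^3\times\{K/2\le|\xi|\le K\}$.
\end{definition}

Such a weight satisfies
\begin{equation}\label{W}
\W\le1,\qquad\int\W\,dx\lesssim1,\qquad\W(t',x')\gtrsim\jb{x-x'}^{-4}\W(t,x)\quad\text{if }|t-t'|\le K^{-1}.
\end{equation}
Let $\phi\in L^2$ have Fourier support in $k+[-1,1]^3$, and let $|t-t_0|\le1$. On such functions $e^{i(t-t_0)\Delta}$ acts by convolution with a kernel of size $O(\jb{x-2(t-t_0)k}^{-4})$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{packet}
|e^{it\Delta}\phi(x)|^2\lesssim\int\jb{x-y-2(t-t_0)k}^{-4}|e^{it_0\Delta}\phi(y)|^2\,dy .
\end{equation}

\subsection{Improved pointwise estimates}
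Let $\Lambda_1=\{|k|\le1\}$ and $\Lambda_K=\{K/2<|k|\le K\}$ for $K\ge2$. We set
\[
\eps=1-s,\qquad F_K=\sum_{k\in\Lambda_K}g_k\,e^{it\Delta}f_k .
\]
For $K\ge8$, the frequencies of $F_K$ lie in $K/4\le|\xi|\le2K$.

\begin{proposition}\label{p:prob}
Let $f\in H^s$ with $0<s<1$. Almost surely there is $C_\omega<\infty$ such that, for all $K$,
\begin{equation}\label{F1}
\|F_K\|_{L^\infty(\R;L^2\cap L^\infty)}\le C_\omega K^{-1+2\eps}.
\end{equation}
Moreover, for all $K\ge2$ and every interval $J$ with $|J|\le1$, there are a tube weight $\W$ of frequency $K$ and a function $r$ such that, on $J\times\R^3$,
\begin{equation}\label{F2}
|\partial_x^\alpha F_K|\lesssim K^{|\alpha|-1+2\eps}\W^{1/2}+r\quad(|\alpha|\le2),\qquad\|r\|_{L^{10/3}_{t,x}}\le C_\omega K^{-10}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the deterministic square function
\[
W_K=K^{2s}\sum_{k\in\Lambda_K}\sum_{|\alpha|\le2}K^{-2|\alpha|}|\partial_x^\alpha e^{it\Delta}f_k|^2 .
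\]
We have $\int W_K\,dx\lesssim1$. By \eqref{packet}, $W_K\lesssim\W$ on $J\times\R^3$ for some tube weight $\W$. The Minkowski, unit-scale Bernstein and Strichartz inequalities give $\|W_K^{1/2}\|_{L^p(\R\times\R^3)}\lesssim_p1$ for $10/3\le p<\infty$.

Let $Y=\partial_x^\alpha F_K(t,x)$ and $\varsigma=K^{|\alpha|-s}W_K(t,x)^{1/2}$. Khinchin's inequality \cite[Lemma 3.1]{BT} reads $\mathbf E|Y|^p\lesssim_p\varsigma^p$. Hence
\[
\mathbf E\big(|Y|^{10/3}\mathbf 1_{|Y|>K^\eps\varsigma}\big)\lesssim_pK^{-\eps(p-10/3)}\varsigma^{10/3}.
\]
Let $r_K=\sum_{|\alpha|\le2}|Y|\mathbf 1_{|Y|>K^\eps\varsigma}$. Taking $p$ large, we get $\sum_KK^{40}\,\mathbf E\|r_K\|_{L^{10/3}(\R\times\R^3)}^{10/3}<\infty$. This proves \eqref{F2}.

The $L^2$ bound in \eqref{F1} follows from $\mathbf E\|F_K(0)\|_{L^2}^2\lesssim K^{-2s}$. The space-time frequencies of $F_K$ lie in a box of volume $O(K^5)$. By Bernstein's inequality,
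\[
\mathbf E\|F_K\|_{L^\infty_{t,x}}^p\lesssim K^5\,\mathbf E\|F_K\|_{L^p_{t,x}}^p\lesssim_pK^{5-sp}.
\]
We take $p>10/\eps$, multiply by $K^{(s-\eps)p}$ and sum over $K$.
\end{proof}

\section{Local energy decay along the wave packets}\label{s:tube}

This section is deterministic. We fix $\delta=1/200$.

\begin{proposition}[Nonlinear local energy decay]\label{p:tube}
Let $K\ge16$ and $A\ge1$, and let $J$ be a compact interval with $|J|\le1$. Let $u=u^\flat+F^\sharp$ be a smooth solution to \eqref{nls} on $J$, where $F^\sharp$ is a smooth solution to the free equation and
\begin{equation}\label{hyp}
\|u^\flat\|_{L^\infty(J;H^1)}\le A,\qquad\|F^\sharp\|_{L^\infty(J;H^{1/2}\cap L^\infty)}\le K^{-40}.
\end{equation}
Then, for every tube weight $\W$ of frequency $K$ and every $M\le K^3$,
\begin{equation}\label{tube}
\big\|\W^{1/2}|P_{\le M}u|^4\big\|_{L^1_tL^2_x(J\times\R^3)}\lesssim A^CK^{-\delta}(1+M/K)^{1/6}.
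\end{equation}
\end{proposition}

The hypotheses of this proposition are in force until the end of the section.

\subsection{Preliminary reductions}
By \eqref{hyp} and Bernstein's inequality, for $M\le K^3$,
\begin{equation}\label{triv}
\|u\|_{L^\infty_t(L^2\cap L^6)}\lesssim A,\qquad\|P_{\le M}u\|_{L^\infty_tL^8_x}^4\lesssim M^{1/2}A^4\le K^{3/2}A^4 .
\end{equation}
Let $J'$ be the set of times in $J$ at distance at least $\tau=K^{-2}$ from its endpoints. By \eqref{triv}, the times in $J\setminus J'$ and the region $\{\W<K^{-4}\}$ contribute $O(A^4K^{-1/2})$ to \eqref{tube}.

Let $E$ be the set of $x$ such that $\W(t,x)\ge K^{-4}$ for some $t\in J$. We cover $J$ by $O(K)$ intervals of length $K^{-1}$. Then \eqref{W} shows that the $5$-neighborhood of $E$ meets $O(K^5)$ unit cubes. We choose $\chi$ as in Proposition~\ref{p:mor}, supported in this neighborhood and equal to $1$ on the $3$-neighborhood of $E$. The local smoothing estimate \eqref{ls} gives
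\[
\int_J\int_{\supp\chi}|\nabla F^\sharp|^2\lesssim K^{-75}.
\]
Hence $\int_Ih^2\lesssim A^2|I|$ for every interval $I\subset J$ with $|I|\ge\tau/2$, where $h=\|\nabla u\|_{L^2(\supp\chi)}$.

By the mean value theorem, any interval $I_0\subset J'$ is therefore contained in an interval $[t_1,t_2]\subset J$ such that $\tau\le t_2-t_1\le|I_0|+2\tau$ and $h(t_1)+h(t_2)\lesssim A$. Proposition~\ref{p:mor} applies on $[t_1,t_2]$. Define
\[
b(t,x)=\int\jb{x-x'}^{-4}|u^\flat(t,x')|^2\,dx',
\]
and note that $m\le2b+2K^{-80}$. For $\theta,\beta\ge K^{-1}$ and $I_0\subset J'$ with $|I_0|\le\theta$, we obtain
\begin{equation}\label{two}
\int_{I_0}\int_{\{\chi=1\}}|u|^{20/3}\lesssim A^7\theta^{3/4},\qquad\int_{J'}\int_{\{\chi=1,\ b\le\beta\}}|u|^{20/3}\lesssim A^6\beta^{1/3}.
\end{equation}

\subsection{Mass and potential energy along the tubes}

\begin{lemma}\label{l:mass}
We have $\displaystyle\int_J\int\W|u^\flat|^2\lesssim A^5K^{-1}$ and $|\partial_tb|\lesssim A^5$.
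\end{lemma}

\begin{proof}
The function $u^\flat$ solves $i\partial_tu^\flat+\Delta u^\flat=|u|^4u$. With $j^\flat=2\Im(\overline{u^\flat}\nabla u^\flat)$,
\[
\partial_t|u^\flat|^2+\dv j^\flat=2|u|^4\Im(\overline{u^\flat}F^\sharp).
\]
Both $j^\flat$ and the right-hand side are $O(A^5)$ in $L^\infty_tL^1_x$. This gives the bound on $\partial_tb$.

Let $\Theta$ be a primitive of $\jb\cdot^{-4}$ on $\R$, which is bounded. We test the identity against $\Theta\big((x-y-2t\xi)\cdot\xi/|\xi|\big)$ and get
\[
2|\xi|\int_J\int\Theta'\big((x-y-2t\xi)\cdot\xi/|\xi|\big)|u^\flat|^2\lesssim A^5 .
\]
The factor $\Theta'$ dominates $\jb{x-y-2t\xi}^{-4}$. It remains to integrate with respect to $\nu$.
\end{proof}

\begin{lemma}\label{l:pot}
Let $K^{-2}\le a\le1$ and $K^{-1}\le\theta\le1$. Let $\Gamma$ be the set of $(t,x)\in J'\times\R^3$ such that $\W(t',x')\ge a^2$ for some $t'\in J'$ and $x'\in\R^3$ with $|t-t'|\le\theta$ and $|x-x'|\le3$. Then
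\[
\iint_\Gamma|u|^{20/3}\lesssim A^8a^{-1/2}\theta^{3/16}.
\]
\end{lemma}

\begin{proof}
Note that $\chi=1$ on $\Gamma$. If $|J|\le\theta$, the first bound in \eqref{two} suffices, so we assume that $|J|>\theta$. We set $\beta=C_1A^5a^{-3/2}\theta^{9/16}$ with $C_1$ large. We cut $J'$ into intervals of length $\theta$, the last one being possibly shorter. Such an interval $I$ is called \emph{bad} if $b(t,x)>\beta$ at some point $(t,x)\in\Gamma$ with $t\in I$.

Suppose that $I$ is bad, and let $(t',x')$ be associated with $(t,x)$ as in the definition of $\Gamma$. Let $t''\in J$ satisfy $|t''-t'|\le K^{-1}$. Since $\beta\ge C_1A^5\theta$, Lemma~\ref{l:mass} gives $b(t'',x)\ge\beta/2$. By \eqref{W},
\[
\int\W(t'',x'')|u^\flat(t'',x'')|^2\,dx''\gtrsim a^2\,b(t'',x)\gtrsim a^2\beta .
\]
These times $t''$ form a set of measure at least $K^{-1}$, located within $2\theta$ of $I$. The sets so obtained have bounded overlap as $I$ varies. By Lemma~\ref{l:mass}, the number of bad intervals is
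\[
\lesssim\frac{A^5}{a^2\beta}\le a^{-1/2}\theta^{-9/16}.
\]
By the first bound in \eqref{two}, the bad intervals contribute $O(A^7a^{-1/2}\theta^{3/16})$ in total. On the rest of $\Gamma$ we have $b\le\beta$, and the second bound in \eqref{two} gives $O(A^6\beta^{1/3})=O(A^8a^{-1/2}\theta^{3/16})$.
\end{proof}

\subsection{From potential energy to Strichartz bounds}
The weighted bound of Lemma~\ref{l:pot} controls the places where $u$ is large. We now use it to count the intervals on which a given frequency behaves like a free wave in the tubes, and we apply the Strichartz estimates on each of them.

\begin{proof}[Proof of Proposition~\ref{p:tube}]
We write
\[
\|\phi\|_X=\|\W^{1/8}\phi\|_{L^4_tL^8_x(J'\times\R^3)},\qquad\text{so that}\qquad\|\phi\|_X^4=\|\W^{1/2}|\phi|^4\|_{L^1_tL^2_x(J'\times\R^3)} .
\]

\smallskip
\noindent\textbf{Low frequencies.}
Let $M\le K^{1/4}$. By \eqref{W}, $P_{\le M}$ is bounded on $L^2(\W(t,\cdot)\,dx)$, uniformly in $t$ and $M$. Lemma~\ref{l:mass} and Bernstein's inequality give
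\begin{equation}\label{low}
\|P_{\le M}u\|_X^4\lesssim\|P_{\le M}u\|_{L^\infty_{t,x}}^3\|\W^{1/2}u\|_{L^2_{t,x}}\lesssim A^6M^{3/2}K^{-1/2}\le A^6K^{-1/8}.
\end{equation}

\smallskip
\noindent\textbf{High frequencies.}
Let $K^{1/4}<M\le K^3$, let $\theta=\max(M^{-1},K^{-1})$, and let $a\in[K^{-2},1]$. We cut $J'$ into $O(M)$ intervals $I$ of length at most $M^{-1}$. Let $E_I$ be the set of $x$ such that $\W(t,x)\ge a^2$ for some $t\in I$. Choose a cutoff $\zeta=\zeta_I$ with bounded derivatives, equal to $1$ on the $1$-neighborhood of $E_I$ and supported in its $3$-neighborhood. Then $I\times\supp\zeta\subset\Gamma$, with $\Gamma$ as in Lemma~\ref{l:pot}.

The function $y=P_M(\zeta u)$ solves
\[
i\partial_ty+\Delta y=P_M\big(\zeta\N(u)\big)+P_M(2\nabla\zeta\cdot\nabla u+u\Delta\zeta).
\]
By \eqref{hyp} and $|I|\le M^{-1}$,
\[
\|y\|_{L^\infty_tL^2_x(I)}+\|P_M(2\nabla\zeta\cdot\nabla u+u\Delta\zeta)\|_{L^1_tL^2_x(I)}\lesssim AM^{-1}.
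\]
Let $Y_I=\int_I\int_{\supp\zeta}|u|^{20/3}$. We cut $I$ into at most $1+M^{5/3}Y_I$ subintervals on each of which this integral is at most $M^{-5/3}$. On such a subinterval, Bernstein's inequality gives
\[
\|P_M(\zeta\N(u))\|_{L^{4/3}_tL^{3/2}_x}\lesssim M^{1/4}\|\zeta\N(u)\|_{L^{4/3}_{t,x}}\lesssim M^{1/4}M^{-5/4}=M^{-1}.
\]
The Strichartz estimate for the admissible pair $(4,3)$ then yields, on this subinterval,
\[
\|y\|_{L^4_tL^8_x}^4\lesssim\big(M^{5/8}\|y\|_{L^4_tL^3_x}\big)^4\lesssim A^4M^{-3/2}.
\]
Moreover, the decay of the kernel of $P_M$ gives $\|P_Mu-y\|_{L^8(E_I)}\lesssim AM^{-10}$ at each time. We sum over all the subintervals and use Lemma~\ref{l:pot}:
\[
\|\mathbf 1_{\W\ge a^2}P_Mu\|_{L^4_tL^8_x(J')}^4\lesssim A^4M^{-3/2}\Big(M+M^{5/3}\sum_IY_I\Big)\lesssim A^{12}\big(M^{-1/2}+a^{-1/2}M^{1/6}\theta^{3/16}\big).
\]
We multiply by $a$ and sum over dyadic $a\in[K^{-2},1]$. The region $\{\W<K^{-4}\}$ is handled by \eqref{triv}. This gives
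\begin{equation}\label{high}
\|P_Mu\|_X^4\lesssim A^{12}\big(K^{-1/8}+M^{1/6}\theta^{3/16}\big)\lesssim A^{12}K^{-1/192}(1+M/K)^{1/6}.
\end{equation}
Indeed, $M^{1/6}\theta^{3/16}$ equals $M^{-1/48}$ if $M\le K$, and $K^{-1/48}(M/K)^{1/6}$ if $M\ge K$.

Since $P_{\le M}$ is the sum of a low frequency part and of $O(\log K)$ dyadic pieces, \eqref{tube} follows from \eqref{low}, \eqref{high} and the triangle inequality in $X$.
\end{proof}

\section{Probabilistic global existence}\label{s:proof}

We assume that $\eps=1-s\le1/100$. We fix $v_0\in H^1$ and $\omega$ as in Proposition~\ref{p:prob}. The rest of the argument only uses \eqref{F1} and \eqref{F2}. The dyadic number $N_0$ will be large in terms of $s$, $f$, $C_\omega$ and $\|v_0\|_{H^1}$.

\subsection{Approximate solutions}
Let $u^n$ be the global smooth solution given by Theorem~\ref{t:ckstt} with data
\[
u^n(0)=P_{\le n}v_0+\sum_{K\le n}F_K(0).
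\]
For $N_0\le N\le n$ we write
\[
u^n=v^n+F,\qquad F=\sum_{N<K\le n}F_K .
\]
We drop the index $n$ when there is no risk of confusion. All the estimates below are uniform in $n$. For $N_0$ large, \eqref{F1} gives
\begin{equation}\label{F3}
\|F_K\|_{L^\infty_t(L^2\cap L^\infty)}\le K^{-1+3\eps}\quad(K>N),\qquad\|F\|_{L^\infty_t(L^2\cap L^\infty)}\lesssim1,\qquad\|v(0)\|_{H^1}\lesssim N^{3\eps}.
\end{equation}

\subsection{Global a priori estimates}

\begin{lemma}\label{l:inc}
Let $|J|\le1$ and $A\ge1$, and assume that $\|v\|_{L^\infty(J;H^1)}\le A$. For $N<K\le n$, $M\le K^3$ and $|\alpha|\le2$,
\begin{align}
\big\|\partial_x^\alpha F_K\,|P_{\le M}u|^4\big\|_{L^1_tL^2_x(J)}&\lesssim A^CK^{|\alpha|-1-\delta+C\eps}(1+M/K)^{1/6},\label{inc1}\\
\int_J\Big|\int\N(u)\,\Delta\overline{F_K}\,dx\Big|\,dt&\lesssim A^CK^{-\delta+C\eps}.\label{inc2}
\end{align}
\end{lemma}

\begin{proof}
Let $F^\sharp$ be the sum of the blocks $F_{K'}$ with $K^{100}<K'\le n$, and let $u^\flat=u-F^\sharp$. By \eqref{F3}, the hypotheses \eqref{hyp} hold with $O(AK^{300\eps})$ in place of $A$. We insert \eqref{F2} in the left-hand side of \eqref{inc1}. Proposition~\ref{p:tube} handles the term involving $\W$. Since $\|u\|_{L^\infty_tL^6_x}\lesssim A$, the other term is at most
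\[
\|r\|_{L^{10/3}_{t,x}}\|P_{\le M}u\|_{L^\infty_tL^{20}_x}^4\lesssim K^{-9}M^{7/5}A^4\le K^{-4}A^4 .
\]
This proves \eqref{inc1}.

For $M\le K/64$, the Fourier supports of $\N(P_{\le M}u)$ and $F_K$ are disjoint. We may therefore replace $\N(u)$ in \eqref{inc2} by
\[
\sum_{M>K/64}\big(\N(P_{\le M}u)-\N(P_{\le M/2}u)\big).
\]
The term of index $M$ is bounded pointwise by a multiple of $|P_Mu|(|P_{\le M}u|^4+|P_{\le M/2}u|^4)$. Moreover $\|P_Mu\|_{L^\infty_tL^2_x}\lesssim AM^{-1+3\eps}$. By \eqref{inc1}, the terms with $M\le K^3$ contribute
\[
\lesssim A^CK^{1-\delta+C\eps}\sum_{M>K/64}M^{-1+3\eps}(M/K)^{1/6}\lesssim A^CK^{-\delta+C\eps}.
\]
For $M>K^3$ we use $\|\Delta F_K\|_{L^\infty}\lesssim K^{1+3\eps}$ and $\|P_{\le M}u\|_{L^8}^4\lesssim M^{1/2}A^4$. These terms contribute
\[
\lesssim A^5K^{1+3\eps}\sum_{M>K^3}M^{-1/2+3\eps}\lesssim A^5K^{-1/4}.\qedhere
\]
\end{proof}

We now choose $s_0$ so that $C\eps\le\delta/2$ for the finitely many absolute exponents $C$ that occur in this section.

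\begin{proposition}[Energy bound]\label{p:energy}
For $N_0\le N\le n$ and $T=N^{\delta/4}$, we have
\[
\|v\|_{L^\infty([-T,T];H^1)}\lesssim N^{10\eps}.
\]
\end{proposition}

\begin{proof}
The conservation of the mass of $u$ and \eqref{F3} give $\|v(t)\|_{L^2}\lesssim N^{3\eps}$. Let
\[
\mathcal E(t)=\int\frac12|\nabla v|^2+\frac16|v+F|^6\,dx,
\]
so that $\mathcal E(0)\lesssim N^{18\eps}$. Since $i\partial_tv=-\Delta v+\N(u)$ and $\partial_tF=i\Delta F$,
\[
\mathcal E'(t)=\Re\int\N(u)\,\overline{i\Delta F}\,dx .
\]
Suppose that $\mathcal E\le N^{20\eps}$ on an interval $I\subset[-T,T]$ containing $0$. We apply \eqref{inc2} with $A\sim N^{10\eps}$ on $O(T)$ intervals of length at most $1$, and we sum over $K>N$. On $I$ we obtain
\[
|\mathcal E(t)-\mathcal E(0)|\lesssim TN^{-\delta+C\eps}\lesssim1 .
\]
Thus $\mathcal E\lesssim N^{18\eps}$ on $I$, and $\mathcal E\le\frac12N^{20\eps}$ there if $N_0$ is large. We conclude by continuity.
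\end{proof}

\begin{proposition}[Critical bound]\label{p:crit}
For fixed $N\ge N_0$ and $T=N^{\delta/4}$, we have
\[
\sup_{n\ge N}\|v^n\|_{S([-T,T])}<\infty .
\]
\end{proposition}

\begin{proof}
Let $A\sim N^{10\eps}$ be the bound of Proposition~\ref{p:energy}, and let $I\subset[-T,T]$ with $|I|\le1$. The function $v$ solves $i\partial_tv+\Delta v=\N(v)+G$, where $G=\N(u)-\N(v)$ and
\[
|\nabla G|\lesssim|F|(|v|+|F|)^3|\nabla v|+|u|^4\sum_{N<K\le n}|\nabla F_K| .
\]
Fix $K_0>N$. By H\"older's inequality and \eqref{F3}, the first term and the terms with $K\le K_0$ are bounded in $L^{10/7}_{t,x}(I\times\R^3)$ by a multiple of $K_0|I|^{1/10}(1+\|v\|_{S(I)})^4$.

For $K>K_0$ we write $|u|^4\lesssim|P_{\le K}u|^4+|P_{>K}u|^4$. By \eqref{inc1},
\[
\|\nabla F_K|P_{\le K}u|^4\|_{L^1_tL^2_x(I)}\lesssim A^CK^{-\delta/2}.
\]
Interpolating between $L^{10/3}_{t,x}$ and $L^{10}_{t,x}$, we find $\|P_{>K}u\|_{L^{40/7}_{t,x}}\lesssim K^{-3/8}(1+\|v\|_{S(I)})$. Hence
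\[
\|\nabla F_K|P_{>K}u|^4\|_{L^{10/7}_{t,x}}\lesssim K^{3\eps-3/2}(1+\|v\|_{S(I)})^4 .
\]
We conclude that $\nabla G=G_1+G_2$ on $I$, with
\begin{equation}\label{G}
\|G_1\|_{L^{10/7}_{t,x}}\lesssim\big(K_0|I|^{1/10}+K_0^{-1}\big)(1+\|v\|_{S(I)})^4,\qquad\|G_2\|_{L^1_tL^2_x}\lesssim A^CK_0^{-\delta/2}.
\end{equation}
Given $\eta>0$, we choose $K_0$ large and then a length $\ell_0$ small, both independent of $n$, so that $\|\nabla G\|_{L^{10/7}_{t,x}+L^1_tL^2_x}\le\eta(1+\|v\|_{S(I)})^4$ whenever $|I|\le\ell_0$.

Let $I$ be such an interval, with left endpoint $t_0$. Let $U$ be the solution to \eqref{nls} with $U(t_0)=v(t_0)$. By Theorem~\ref{t:ckstt}, $I$ is the union of at most $C(A)$ consecutive intervals $I_i=[t_i,t_{i+1}]$ on which $\|U\|_{S(I_i)}\le\eta_0$, where $\eta_0$ is a small absolute constant. Put
\[
d_i=\|v-U\|_{S(I_i)}+\|\nabla(v-U)\|_{L^\infty(I_i;L^2)} .
\]
The Strichartz estimates give
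\[
d_i\lesssim\|\nabla(v-U)(t_i)\|_{L^2}+(\eta_0+d_i)^4d_i+\eta(1+d_i)^4,
\]
and the same bound holds on $[t_i,t]$ for $t\in I_i$. If $\eta$ is small in terms of $A$, continuity and induction yield $d_i\le C^{i+1}\eta\le1$. Hence $\|v\|_{S(I)}\le C(A)$. We cover $[-T,T]$ by $O(T/\ell_0)$ such intervals.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\mbox{}

\smallskip
\noindent\textbf{Global existence.}
Fix $N\ge N_0$ and $T=N^{\delta/4}$. By Proposition~\ref{p:crit} and \eqref{F3}, the sequence $(u^n)$ is bounded in $L^{10}([-T,T]\times\R^3)$. On a subinterval $I$ containing $t_0$,
\[
\|u^n-u^{n'}\|_{L^\infty_tL^2_x\cap L^{10/3}_{t,x}}\lesssim\|(u^n-u^{n'})(t_0)\|_{L^2}+\big(\|u^n\|_{L^{10}_{t,x}}+\|u^{n'}\|_{L^{10}_{t,x}}\big)^4\|u^n-u^{n'}\|_{L^{10/3}_{t,x}} .
\]
We can absorb the last term after dividing $[-T,T]$ into a bounded number of subintervals. Since $u^n(0)\to f^\omega+v_0$ in $L^2$, the sequence $(u^n)$ converges in $C([-T,T];L^2)\cap L^{10/3}_{t,x}$. Its limit $u$ lies in $L^{10}_{t,x}$ and solves \eqref{nls}. As $N$ is arbitrary, $u$ is global.

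Let $v=u-\sum_{K>N}F_K=\lim_nv^n$. Proposition~\ref{p:energy} and \eqref{F1} give
\[
\|u(t)-e^{it\Delta}f^\omega\|_{H^1}\le\|v(t)\|_{H^1}+\sum_{K\le N}\|F_K(t)\|_{H^1}\lesssim N^{10\eps},\qquad|t|\le N^{\delta/4}.
\]
Taking $N\sim N_0+\jb t^{4/\delta}$ proves \eqref{growth}.

\smallskip
\noindent\textbf{Continuity in $H^1$.}
Fix $K_0>N$. By \eqref{G} and Proposition~\ref{p:crit}, on $[-T,T]$ we can write $\nabla\N(u^n)$ as the sum of two sequences. The first is bounded in $L^{10/7}_{t,x}$, and the second is $O(TA^CK_0^{-\delta/2})$ in $L^1_tL^2_x$. Along a subsequence, the first converges weakly in $L^{10/7}_{t,x}$, and the Duhamel integral of its limit belongs to $C([-T,T];L^2)$.

Passing to weak limits in Duhamel's formula for $\nabla v^n$, we see that $\nabla v$ lies within $O(TA^CK_0^{-\delta/2})$ of $C([-T,T];L^2)$, in the uniform norm. Letting $K_0\to\infty$ gives $v\in C([-T,T];H^1)$.

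\smallskip
\noindent\textbf{Uniqueness.}
Let $u_1,u_2\in e^{it\Delta}f^\omega+C(I;H^1)$ be two solutions on a compact interval $I$, and let $d=u_1-u_2$. The function $e^{it\Delta}f^\omega$ is bounded by \eqref{F1}, and a continuous curve in $H^1$ has compact range in $L^6$. Hence, for any $\eta>0$, we have $|u_1|+|u_2|\le B+g$ with $B$ constant and $\|g\|_{L^\infty_tL^6_x}\le\eta$. On a subinterval $I'$ containing a time at which $d$ vanishes, the endpoint Strichartz estimate gives
\[
\|d\|_{L^\infty_tL^2_x\cap L^2_tL^6_x}\lesssim B^4|I'|\,\|d\|_{L^\infty_tL^2_x}+\eta^4\|d\|_{L^2_tL^6_x}.
\]
We choose $\eta$ small and then $|I'|$ small, and obtain $d=0$ on $I'$. Iterating completes the proof of Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
We take $g_k=1$. It suffices to check \eqref{F1} and \eqref{F2}. Let $c_k=\|f_k\|_{L^2}$, so that $\sum_{k\in\Lambda_K}c_k\lesssim K^{-s}$. The unit-scale Bernstein inequality gives \eqref{F1}. Omitting the indices with $c_k=0$, we have
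\[
|\partial_x^\alpha F_K|^2\le\Big(\sum_{k\in\Lambda_K}c_k\Big)\sum_{k\in\Lambda_K}c_k^{-1}|\partial_x^\alpha e^{it\Delta}f_k|^2 .
\]
Together with \eqref{packet}, this gives \eqref{F2} with $r=0$.
\end{proof}

\appendix
\section{Elliptic estimates for the weight}\label{s:app}

We use the following theorem of Aubin and Yau \cite{Aubin,Yau}. On a compact K\"ahler manifold $(X,\omega_0)$ of complex dimension $d$, and for every real $\gamma\in C^\infty(X)$, there is a unique real $\ph\in C^\infty(X)$ such that $\omega_0+i\partial\bar\partial\ph>0$ and $(\omega_0+i\partial\bar\partial\ph)^d=e^{\ph+\gamma}\omega_0^d$.

\begin{proof}[Proof of Lemma~\ref{l:weight}]
At a fixed time, we apply this theorem on the flat torus $\mathbb C^3/(L\Z^3+i\Z^3)$, with $\gamma=\log(1+\rho)$ depending only on the real part of the variable. By uniqueness, $\ph$ also depends only on the real part. With a suitable normalization of $\omega_0$, the equation is then \eqref{ma}.

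The linearized operator $\mA^{-1}:D^2-1$ is an isomorphism from $C^{k+2,1/2}(\T)$ onto $C^{k,1/2}(\T)$ for every $k\ge0$, by the maximum principle and Schauder theory. The implicit function theorem and uniqueness show that $\ph$ is smooth in time.

(i) At a maximum of $\ph$ we have $\det\mA\le1$, hence $\ph\le0$. Since $D^2\ph\ge-\mathrm{Id}$,
\[
0\ge\ph(x+\nabla\ph(x))\ge\ph(x)+\tfrac12|\nabla\ph(x)|^2 .
\]
The last assertion follows from $e^{-a}(a+a^2)\lesssim1-e^{-a}$ for $a\ge0$.

(ii) The function $\det(\mathrm{Id}+D^2\ph)-1$ is the divergence of a periodic vector field, so it has zero mean.

(iii) We slide paraboloids below the graph of $\ph$, as in the Alexandrov--Bakelman--Pucci estimate \cite{CC}. Let $\eta=\kappa/7$ and suppose that $\ph(x_0)<-7\eta$. Let $\mathcal C$ be the set of points $x\in\R^3$ that minimize $\ph+\frac\eta2|\cdot-y|^2$ for some $y$ with $|y-x_0|\le1$. At such a point,
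\[
y=x+\eta^{-1}\nabla\ph(x),\qquad D^2\ph(x)+\eta\,\mathrm{Id}\ge0,\qquad\ph(x)\le-6\eta-\frac\eta2|x-y|^2 .
\]
In particular $w(x)\le e^{-6\eta}\le(1-\eta)^3$, and $w(x)\lesssim_\eta\jb{x-x_0}^{-4}$. The determinant is superadditive on nonnegative matrices. Hence, on $\mathcal C$,
\[
\det(D^2\ph+\eta\,\mathrm{Id})\le\det\mA-(1-\eta)^3\le w\rho .
\]
The map $x\mapsto x+\eta^{-1}\nabla\ph(x)$ sends $\mathcal C$ onto the closed unit ball centered at $x_0$. The area formula gives
\[
\frac{4\pi}3\le\eta^{-3}\int_{\mathcal C}w\rho\,dx\lesssim_\eta\int_{\R^3}\jb{x-x_0}^{-4}\rho\,dx .
\]
This is impossible if $c(\kappa)$ is small enough.
\end{proof}

\end{document}
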